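# Rapid decay implies the Novikov conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Lafforgue's assembly map is rationally injective for every countable group and every unconditional completion of its group algebra. This gives rational injectivity in the Bost conjecture for all groups, and the Novikov conjecture for all groups with property RD. We also prove that the Cheeger–Gromov and Atiyah–Patodi–Singer rho invariants of a spin manifold of positive scalar curvature vanish whenever the fundamental group is torsion-free.

## 1. Results

Let $\Gamma$ be a countable discrete group. An *unconditional completion* $\mathcal A(\Gamma)$ is a Banach algebra completion of $\mathbb C\Gamma$ in which $|a|\le|b|$ pointwise implies $\|a\|\le\|b\|$. Lafforgue [L2] constructed an assembly map
$$\mu_{\mathcal A}:K_*^\Gamma(\underline E\Gamma)\to K_*(\mathcal A(\Gamma)).$$
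The Bost conjecture asserts that it is bijective for $\mathcal A=\ell^1$.

**Theorem A.** *The map $\mu_{\mathcal A}$ is rationally injective for every $\Gamma$ and every unconditional completion $\mathcal A$.*

The group $\Gamma$ has *property RD* if $\|a\|_{C_r^*\Gamma}\le C\|(1+\ell)^sa\|_2$ on $\mathbb C\Gamma$, for some length function $\ell$ and some $C,s$.

**Corollary B.** *If $\Gamma$ has property RD, the Baum–Connes map $K_*^\Gamma(\underline E\Gamma)\to K_*(C_r^*\Gamma)$ is rationally injective. In particular, $\Gamma$ satisfies the Novikov conjecture on higher signatures.*

**Theorem C.** *Let $N$ be a closed odd-dimensional spin manifold of positive scalar curvature, with a principal $\Gamma$-cover. Lott's delocalized eta invariant $\eta_g$ of the Dirac operator converges for every $g\ne1$, and vanishes if $g$ has infinite order. If $\Gamma$ is torsion-free, the Cheeger–Gromov invariant $\rho_{(2)}$ vanishes, and so does the APS invariant $\rho_\pi$ of every finite-dimensional unitary representation $\pi$ of $\Gamma$.*

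We do not prove integral injectivity or surjectivity.

### Previous results

Connes and Moscovici [CM] proved the Novikov conjecture for groups that have RD *and* polynomially bounded cohomology. Corollary B removes the second hypothesis.

Lafforgue [L2] proved that $\mu_{\mathcal A}$ is bijective under geometric hypotheses such as strong bolicity. The Bost conjecture also holds for colimits of hyperbolic groups [BEL]. Other injectivity theorems assume a coarse embedding into Hilbert space [Yu], a Banach space embedding of finite complexity [TY], or polynomial contractibility [En].

Ogle's preprint [Og] claims rational injectivity on $K_*(B\Gamma)$ for $\mathcal A=\ell^1$ and finitely presented $\Gamma$. We do not use this claim, and it does not imply Corollary B. Theorem A fails with $C_r^*\Gamma$ in place of $\mathcal A(\Gamma)$, by a recent counterexample [OA2].

The vanishing of $\rho_{(2)}$ and $\rho_\pi$ was known for torsion-free groups whose maximal Baum–Connes map is bijective [Ke, PS, HR]. Convergence of $\eta_g$ was proved under growth, hyperbolicity or large-gap assumptions [Lo, CWXY, WXY]. The primary invariants have recently been treated for arbitrary groups: simplicial norms in [MWXYZ], and higher $\hat A$-genera in [PSC]. Theorem C treats the secondary invariants.

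### Method

Hochs, Wang and Wang [HWW] obtain an index formula from a parametrix that is an *exact inverse* on the end of a manifold. The remainder is then an interior term plus a collar term, and its trace only needs to converge absolutely.

Our proof of Theorem A has a similar structure, with the operator $d-\iota$ on the space of loops in $\Gamma$, where $\iota$ is contraction with the generator of rotation. The "end" consists of loops that are spread out in $\Gamma$. Given an invariant one-form $\beta$ there with $\iota\beta=1$, the form $Q=-\beta\sum_j(d\beta)^j$ satisfies $(d-\iota)Q=1$, as in [BV]. For a cutoff $\chi$, the remainder is
$$1-(d-\iota)\big((1-\chi)Q\big)=\chi+d\chi\wedge Q .$$
It is supported on concentrated loops, where the growth of a group cocycle is irrelevant. The main work, in Sections 2 and 3, is to find $\beta$ for which the collar term decays rapidly with the degree. In Section 7 we use the parametrix of [HWW] in its original setting.

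## 2. Two approximations of the maximum

Let $Y$ be a connected graph of degree at most $d_0$, on which a countable group $Z$ acts by automorphisms. Fix an integer $h=h(d_0)\ge1$ such that balls of radius $n$ have at most $e^{hn}$ vertices. Constants $C$ depend only on $d_0$ unless otherwise indicated. Let $R$ be a sufficiently large integer, and put $\epsilon=10^{-3}$.

Following [BG], set $f_x(y)=(1-d(x,y)/R)_+$. Then
$$\|f_x-f_{x'}\|_\infty\le\min(1,d(x,x')/R).$$
Let $\mathcal C$ be the convex hull of the $f_x$. If $u=\sum\mu(x)f_x\in\mathcal C$ and $u(y)>1/2$, then $\mu(B(y,R))>1/2$. Hence
$$H(u):=\{y:u(y)>1/2\}\ \text{ has diameter at most }2R,\qquad |H(u)|\le e^{2hR}.\tag{2.1}$$

For $\xi\in[0,\epsilon]^Y$ put $\Lambda_\xi(u)=\max(3/4,\sup(u+\xi))$, and write $\Lambda=\Lambda_0$. Add a fictitious vertex $*$ at which $u+\xi$ has the constant value $3/4$. Let $p=2hR+1$. For $0<\delta\le\epsilon$, define $G=G_{\delta,\xi}(u)$ by
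$$\sum_{y\in Y\cup\{*\}}z_y^p=1,\qquad z_y=\delta^{-1}\big(u(y)+\xi(y)-G\big)_+ .$$
By the implicit function theorem, $G$ is $C^{p-1}$ on finite-dimensional spaces of finitely supported functions.

**Lemma 2.1.** *For $u\in\mathcal C$ we have $|G(u)-\Lambda(u)|\le\epsilon$ and $|G'(u)v|\le\|v\|_\infty$. Moreover*
$$G''(u)=\sum_yc_y\,l_y\otimes l_y,\qquad c_y>0,\qquad\sum_yc_y\le CR/\delta,\qquad|l_y(v)|\le2\|v\|_\infty .$$
*The functionals $l_y$ involve only vertices at which $u+\xi>\Lambda_\xi(u)-\delta$.*

*Proof.* The definition gives $\Lambda_\xi-\delta\le G\le\Lambda_\xi$. So a vertex of $Y$ with $z_y>0$ satisfies $u+\xi>\Lambda_\xi-\delta$ and lies in $H(u)$. Differentiating the defining equation twice, with $v(*)=0$, gives
$$G'v=\frac{\sum z_y^{p-1}v(y)}{\sum z_y^{p-1}},\qquad l_y(v)=v(y)-G'v,\qquad c_y=\frac{p-1}{\delta}\,\frac{z_y^{p-2}}{\sum z_{y'}^{p-1}},$$
where only indices with $z_y>0$ occur. The denominator is at least $1$. Hölder's inequality and (2.1) give $\sum z_y^{p-2}\le(e^{2hR}+1)^{2/p}\le e^2$. ∎

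A suitable $\xi$ makes the rank of $G''$ polynomial in $R$ on all of $\mathcal C$. The proof combines Maurey's sampling argument with exponential tie-breaking as in [MPX].

**Lemma 2.2.** *Let $\delta=R^{-2}$. There is a $Z$-invariant probability measure on $[0,\epsilon]^Y$ such that, almost surely, for every $u\in\mathcal C$ the set*
$$T(u)=\{y\in Y:u(y)+\xi(y)\ge\Lambda_\xi(u)-3\delta\}$$
*has at most $R^7$ elements.*

*Proof.* Put $r=R^7$, $n=pR^4$ and $B_z=B(z,2R)$. Let $V_z$ be the set of averages of $n$ functions $f_x|_{B_z}$, with repetitions allowed. Then
$$|V_z|\le(e^{3hR}+1)^n\le e^{CR^6}.$$
Given $u=\sum\mu(x)f_x$, sample $n$ points from $\mu$. Since $2|B_z|e^{-2n\delta^2}<1$, Hoeffding's inequality shows that some $v\in V_z$ is within $\delta$ of $u$ throughout $B_z$.

Let $\mathcal E_z$ be the event that, for some $v\in V_z$, at least $r+1$ values of $v+\xi$ lie within $5\delta$ of its maximum. If $|T(u)|>r$ and $z\in T(u)$, then $T(u)\subset H(u)\subset B_z$, so $\mathcal E_z$ occurs. It therefore suffices to avoid all the $\mathcal E_z$.

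First let the $\xi(y)$ be independent exponential variables of rate $\lambda=p/\epsilon$, and fix $v$. Condition on the $(r+1)$-st largest value $t$ of $v+\xi$ and on the set of the $r$ vertices above it. By memorylessness, the values at those vertices are independent, each distributed as $\max(t,v(y))$ plus an exponential variable. They are all at most $t+5\delta$ with probability at most $(5\lambda\delta)^r\le e^{-r}$.

The event that $\xi\le\epsilon$ on $B_z$ has probability at least $1-1/e$. So for independent exponentials conditioned to lie in $[0,\epsilon]$,
$$\mathbb P(\mathcal E_z)\le2e^{CR^6-R^7}.$$
Each $\mathcal E_z$ shares variables with at most $D=e^{4hR}$ others, and $e(D+1)\mathbb P(\mathcal E_z)\le1$.

Under this condition, the Moser–Tardos theorem [MT, Theorem 1.2] gives the following for finite systems. If one repeatedly chooses any event that occurs and resamples its variables, each event is resampled at most $1/D$ times in expectation.

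Give the vertices independent uniform labels. In each of infinitely many rounds, visit the $z$ in order of their labels, and resample $\mathcal E_z$ if it occurs. Almost surely the dependency graph has no infinite path with decreasing labels. Thus, given the labels, the history at $z$ through finitely many rounds is part of a run of the algorithm on a finite system. By monotone convergence, each event is resampled only finitely often.

The variables therefore stabilize, and the limit avoids every $\mathcal E_z$. The procedure is equivariant, so the law of the limit is invariant. ∎

Write $G_1=G_{\epsilon,0}$ and $G_2=G_{R^{-2},\xi}$, with $\xi$ as in Lemma 2.2. Averaging over $\xi$ is denoted by $\mathbb E$.

## 3. A connection with small curvature

A *loop with $n+1$ jumps* consists of vertices $x_i\in Y$ and times $\theta_i\le\theta_{i+1}$, for $i\in\mathbb Z$, with
$$x_{i+n+1}=x_i,\qquad\theta_{i+n+1}=\theta_i+1 .$$
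It defines a step function $x(s)$, equal to $x_i$ on $[\theta_i,\theta_{i+1})$. For each vertex sequence we consider differential forms in $\theta_0,\dots,\theta_n$. Let $\iota$ be contraction with $\sum_i\partial_i$.

A family of such forms is *natural* if it is invariant under simultaneous translation of the $\theta_i$ and is compatible with the three operations that preserve the step function:

- shifting the index $i$;
- deleting $x_i$ on the face $\theta_i=\theta_{i+1}$;
- forgetting $\theta_i$ when $x_{i-1}=x_i$.

All our forms are built from integrals $\int F(s,x(s))\,ds$ and their differentials, so the three compatibilities are automatic.

**Norms.** Choose weights $w_i\ge1+d(x_{i-1},x_i)$ and put $|\sum a_id\theta_i|^2=\sum|a_i|^2/w_i^2$. For a form $\omega$ at a point, let $\|\omega\|$ be the infimum of $\sum|a_1|\cdots|a_j|$ over all expressions $\omega=\sum a_1\wedge\dots\wedge a_j$ in covectors. This norm is submultiplicative. For a real two-form put
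$$\mathcal N(\omega)=\inf\Big\{\sum_l(|a_l||b_l|)^{1/2}:\ \omega=\sum_la_l\wedge b_l\Big\}.$$
Then $\mathcal N$ is subadditive, and
$$\mathcal N(\omega)\le(\operatorname{rank}\omega\cdot\|\omega\|)^{1/2},\qquad\|\omega^j\|\le\mathcal N(\omega)^{2j}/j!.\tag{3.1}$$
For the first inequality, take the orthonormal normal form $\omega=\sum\lambda_le_{2l-1}\wedge e_{2l}$ with $\lambda_l>0$. It has $\|\omega\|=\sum\lambda_l$, and Cauchy–Schwarz applies. For the second, put $t_l=(|a_l||b_l|)^{1/2}$. Then
$$\|\omega^j\|\le j!\sum_{|J|=j}\prod_{l\in J}t_l^2\le j!\Big(\frac{(\sum t_l)^j}{j!}\Big)^2 .$$

Set $\bar u=\int_0^1f_{x(s)}\,ds$ and $\varepsilon_R=(\log R/R)^{1/2}$.

**Proposition 3.1.** *Let $m\ge R^{20}$. On loops with at most $m$ jumps and $\Lambda(\bar u)<0.97$, there is a natural one-form $\beta$, depending $Z$-equivariantly on $\xi$, such that*
$$\iota\beta=1,\qquad|\beta(\partial_i)|\le C,\qquad|d\beta(\partial_i,\partial_j)|\le C_{R,m},\qquad\mathcal N(d\beta)\le Cm\varepsilon_R .$$

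*Proof.* Let $P_t$ be the heat kernel of $\mathbb R/\mathbb Z$. For $t\le1$ and $j\le3$,
$$\|\partial_s^jP_t\|_1\le Ct^{-j/2},\qquad\|\partial_s^jP_t\|_2\le Ct^{-j/2-1/4}.\tag{3.2}$$
Put $u(t,s)=\int_0^1P_t(s-s')f_{x(s')}\,ds'\in\mathcal C$. With $v_i=f_{x_{i-1}}-f_{x_i}$, we have
$$du=\sum_iP_t(s-\theta_i)v_i\,d\theta_i,\qquad\iota\,du=-\partial_su .$$
Let $t_0=(\epsilon/m)^2$ and $t_1=(R^{20}/m)^2$. Let $G$ mean $G_1$ for $t<t_1$ and $G_2$ for $t>t_1$. Define
$$\alpha_J=\int_J\int_0^1G'(u)[\partial_sdu]\,ds\,dt,\qquad\alpha=\alpha_{[t_0,1]},\qquad E=\iota\alpha .$$

*Step 1: a lower bound for $E$.* By the heat equation, $\iota\,G'(u)[\partial_sdu]=-\partial_tG(u)$. Hence
$$E=\int_0^1\Big(G_1(u(t_0,s))-G_1(u(t_1,s))+G_2(u(t_1,s))-G_2(u(1,s))\Big)\,ds .$$
The set of $s\in[0,1]$ with $x(s+a)\ne x(s)$ has measure at most $m|a|$. Averaging over a Gaussian $a$ of variance $2t_0$ gives
$$\int_0^1\Lambda(u(t_0,s))\,ds\ge\int_0^1u(t_0,s)(x(s))\,ds\ge1-m\sqrt{2t_0}\ge1-2\epsilon .$$
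Also $\|u(1,s)-\bar u\|_\infty\le\epsilon$. Lemma 2.1 now gives
$$E\ge1-\Lambda(\bar u)-7\epsilon\ge0.02 .$$

Set $\beta=\alpha/E$. Lemma 2.1 and (3.2) give $|\alpha(\partial_i)|\le C$, $|\partial_iE|\le4$ and $|d\alpha(\partial_i,\partial_j)|\le C_{R,m}$. In particular $\mathcal N(dE\wedge\alpha)\le C\sqrt m$. It remains to bound $\mathcal N(d\alpha)$.

*Step 2: a bilinear estimate.* For functions $K,K'$ of $(t,s,\theta)$, put
$$\omega_J[K,K']=\int_J\int_0^1\sum_{i,j}G''(u)(v_i,v_j)\,K(t,s,\theta_i)K'(t,s,\theta_j)\,d\theta_i\wedge d\theta_j\,ds\,dt .$$
Then $d\alpha_J=\omega_J[P,\partial_sP]$, where $P=P_t(s-\theta)$. By Lemma 2.1 the integrand equals
$$\sum_yc_y\Big(\sum_il_y(v_i)K(t,s,\theta_i)\,d\theta_i\Big)\wedge\Big(\sum_jl_y(v_j)K'(t,s,\theta_j)\,d\theta_j\Big),$$
and $|l_y(v_i)|\le2w_i/R$. Write $\|K\|_t=\sup_\theta\|K(t,\cdot,\theta)\|_2$. Cauchy–Schwarz in $s$ gives
$$\|\omega_J[K,K']\|\le\frac{Cm}{R\delta}\int_J\|K\|_t\|K'\|_t\,dt,\tag{3.3}$$
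where $\delta$ is the parameter of the function $G$ used on $J$.

*Step 3: short scales.* On $J=[t_0,t_1]$ we have $\delta=\epsilon$. By (3.2) and (3.3),
$$\|d\alpha_J\|\le\frac{Cm}{R}\log\frac{t_1}{t_0}\le Cm\varepsilon_R^2 .$$
The rank is at most $m$, so (3.1) gives $\mathcal N(d\alpha_J)\le Cm\varepsilon_R$.

*Step 4: long scales.* Here $\delta=R^{-2}$. Split $[t_1,1]$ into intervals $J=[\sigma^2,4\sigma^2]\cap[0,1]$, where $\sigma=2^lR^{20}/m$ and $l\ge0$. Put
$$\kappa=(m\sigma)^{-1/4}=2^{-l/4}R^{-5}.$$
Cut $J\times[0,1]$ into a grid of rectangles with sides at most $\kappa\sigma^2$ and $\kappa\sigma$. The number of rectangles needed is at most $C/(\kappa^2\sigma)=Cm\kappa^2$.

Obtain $K$ and $K'$ from $P$ and $\partial_sP$ by freezing $(t,s)$ at the lower left corner of each rectangle. Freezing first $t$ and then $s$, and using (3.2), we get
$$\|P-K\|_t\le C\kappa\sigma^{-1/2},\qquad\|\partial_sP-K'\|_t\le C\kappa\sigma^{-3/2}.$$
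By (3.3), the form $\omega'=\omega_J[K,K']$ satisfies
$$\|\omega'\|\le CmR,\qquad\|d\alpha_J-\omega'\|\le CmR\kappa .$$

On each rectangle, $u$ differs from its corner value $u_c$ by at most $C\kappa\le\delta$ in the sup norm. So throughout the rectangle, $G_2''(u)$ involves only vertices of $T(u_c)$. The rectangle's contribution to $\omega'$ therefore lies in the second exterior power of the span of the covectors
$$du_c(y),\quad d(\partial_su)_c(y),\qquad y\in T(u_c).$$
By Lemma 2.2 there are at most $2R^7$ of these. Thus $\operatorname{rank}\omega'\le CR^7m\kappa^2$, and (3.1) gives
$$\mathcal N(d\alpha_J)\le Cm\big(R^4\kappa+(R\kappa)^{1/2}\big).$$
The sum over $l$ is at most $Cm/R$. Together with Step 3, this proves the proposition. ∎

**Concentrated loops.** Choose a smooth $\chi_0:\mathbb R\to[0,1]$ equal to $0$ below $0.91$ and to $1$ above $0.95$. Put $\chi=\chi_0(G_1(\bar u))$. Then $\beta$ is defined near the support of $1-\chi$, while $\max\bar u>0.9$ near the support of $\chi$.

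Let $\bar\mu=\int_0^1\delta_{x(s)}\,ds$. Choose a smooth $\psi_0:\mathbb R\to[0,1]$ equal to $0$ below $0.6$ and to $1$ above $0.7$. Where $\max\bar u>0.9$, define a probability vector
$$\rho(y)=\frac{\bar\mu(y)\psi_0(\bar u(y))}{\sum_{y'}\bar\mu(y')\psi_0(\bar u(y'))}.$$
If $\bar u(y_0)>0.9$, Markov's inequality gives $\bar\mu(B(y_0,R/5))\ge1/2$, and $\bar u\ge0.7$ on that ball. So the denominator is at least $1/2$. Consequently
$$\iota\,d\chi=0,\qquad\iota\,d\rho=0,\qquad|\partial_i\chi|+\|\partial_i\rho\|_1\le C.\tag{3.4}$$
The vector $\rho$ is supported on vertices of the loop that lie in $H(\bar u)$.

## 4. Cyclic cochains

Let $\Gamma$ be finitely generated, with its left-invariant word metric, and put $w(\gamma)=1+|\gamma|$. Fix $g\in\Gamma$ with centralizer $Z$.

A *$g$-loop* is defined like a loop in $\Gamma$, except that $x_{i+n+1}=gx_i$. Its *word* is $(\gamma_0,\dots,\gamma_n)$, where $\gamma_i=x_{i-1}^{-1}x_i$. Vertex sequences modulo $Z$ correspond bijectively to words whose product is conjugate to $g$. We use the weights $w_i=w(\gamma_i)$.

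For a natural $Z$-invariant $n$-form $\Omega$ on $g$-loops, put
$$I\Omega(\gamma_0,\dots,\gamma_n)=\int_{\Delta^n}\Omega,\qquad\Delta^n=\{0=\theta_0\le\theta_1\le\dots\le\theta_n\le1\},$$
and let $I\Omega$ vanish on all other words. Hadamard's inequality gives
$$|I\Omega(\gamma_0,\dots,\gamma_n)|\le\frac{\sup\|\Omega\|}{n!}\prod_iw(\gamma_i).\tag{4.1}$$

Let $b$ be the Hochschild coboundary on $\mathbb C\Gamma$. On normalized cochains, Connes's operator is
$$B\phi(\gamma_0,\dots,\gamma_n)=\sum_{j=0}^n(-1)^{nj}\phi(1,\gamma_j,\dots,\gamma_n,\gamma_0,\dots,\gamma_{j-1}).$$
The next lemma is the familiar relation between cyclic cohomology and loop spaces [J].

**Lemma 4.1.** *The cochain $I\Omega$ is normalized, $bI\Omega=-I\,d\Omega$, and $BI\Omega=I\,\iota\Omega$.*

*Proof.* If $\gamma_i=1$ with $i\ge1$, then $\Omega$ is pulled back by forgetting $\theta_i$, so its integral vanishes.

The face $\theta_i=\theta_{i+1}$ of $\Delta^n$ has boundary orientation $-(-1)^i$. It merges $\gamma_i$ with $\gamma_{i+1}$, cyclically if $i=n$. Stokes's theorem gives the formula for $b$.

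If $\Omega$ has degree $n+1$, translation invariance identifies $\int_{\Delta^n}\iota\Omega$ with the integral of $\Omega$ over $\{-1\le\theta_0\le0\}$. Split this region into the pieces $\theta_{j-1}\le0\le\theta_j$, for $1\le j\le n+1$. Insert a trivial jump at time $0$. The $j$-th piece becomes the simplex of the word $(1,\gamma_j,\dots,\gamma_{j+n})$, with orientation $(-1)^{nj}$. ∎

Suppose now that $g$ has finite order $o$. Let $q$ be even, and let $c$ be a real alternating $Z$-invariant $q$-cocycle on the set $\langle g\rangle\backslash\Gamma$, viewed as a function on $\Gamma^{q+1}$. Since $Z/\langle g\rangle$ acts freely on this set, such cocycles represent every class in
$$H^q(Z/\langle g\rangle;\mathbb R)=H^q(Z;\mathbb R).$$
We assume nothing about the growth of $c$.

**Proposition 4.2.** *Let $\vartheta>0$. For every sufficiently large $R$ there is a constant $C'$ such that, for all sufficiently large $k$, there are bounded normalized cochains $\phi_0,\phi_2,\dots,\phi_{2k}$ with the following properties.*

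1. *$b\phi_{2j-2}+B\phi_{2j}=0$ for $1\le j\le k$.*
2. *$|b\phi_{2k}(\gamma_0,\dots,\gamma_{2k+1})|\le C'\vartheta^k\dfrac{k!}{(2k)!}\prod_iw(\gamma_i)$.*
3. *The $\phi_{2j}$ and $b\phi_{2k}$ vanish on a word unless some cyclic rotation of it has product conjugate to $g$ and of length at most $2R$.*
4. *On the word of a $g$-loop whose vertex set has diameter at most $R/100$, we have $\phi_q=c(x_0,\dots,x_q)$, and $\phi_{2j}=0$ for $2j\ne q$.*

*Proof.* A $g$-loop with at most $2k+2$ jumps gives a loop $s\mapsto x(os)$ in the Cayley graph, with at most $m=o(2k+2)$ jumps. Pull back $\chi$, $\rho$ and $o\beta$, and call the last form $\beta$ again. Pullback does not increase the norms of covectors. Thus $\iota\beta=1$ and $\mathcal N(d\beta)\le C_gk\varepsilon_R$. Translation invariance gives $\iota\,d\beta=0$.

Near the support of $\chi$, define
$$W=\sum_{y_0,\dots,y_q}c(y_0,\dots,y_q)\,\rho(y_0)\,d\rho(y_1)\wedge\dots\wedge d\rho(y_q).$$
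By (3.4), $\iota W=0$. The cocycle identity writes $c$ as a sum of functions each independent of one variable. Since $\sum_yd\rho(y)=0$, it follows that $dW=0$.

The set $H(\bar u)$ is $g$-invariant and has diameter at most $2R$. So its points satisfy $|y^{-1}gy|\le2R$. The elements $y$ with this property form finitely many $Z$-orbits. Hence only finitely many $Z$-orbits of tuples occur in $W$, and (3.4) gives
$$|W(\partial_{i_1},\dots,\partial_{i_q})|\le C_{R,c},\qquad\|d\chi\wedge W\|\le C_{R,c}\,k^{q+1}.\tag{4.2}$$

Put $\Omega_n=0$ for $n<q$, and
$$\Omega_q=\chi W,\qquad\Omega_{q+2j+2}=\mathbb E\big[\beta\wedge(d\beta)^j\big]\wedge d\chi\wedge W .$$
The average is taken after the exterior products, and it makes the forms $Z$-invariant. Each vertex sequence involves only finitely many of the bounded variables $\xi(y)$, so $\mathbb E$ commutes with $d$ and $\iota$. We obtain
$$d\Omega_{q+2j}=\mathbb E\big[(d\beta)^j\big]\wedge d\chi\wedge W=\iota\,\Omega_{q+2j+2}.$$

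Set $\phi_{2j}=I\Omega_{2j}$. These cochains are bounded by Proposition 3.1 and (4.2), and Lemma 4.1 gives (1).

Put $j=k-q/2$. By (3.1), (4.1) and (4.2),
$$|b\phi_{2k}|\le\frac{C_{R,c}\,k^{q+1}}{(2k+1)!}\,\frac{(C_gk\varepsilon_R)^{2j}}{j!}\prod_iw(\gamma_i).$$
Since $k^{2j}/j!\le k^{2k}/k!\le e^{2k}k!$, this gives (2) as soon as $(eC_g\varepsilon_R)^2<\vartheta$.

On the support of $\chi$, some vertex $x_i$ lies in $H(\bar u)$. Then $\gamma_{i+1}\cdots\gamma_{i+n+1}=x_i^{-1}gx_i$ has length at most $2R$, which gives (3).

In the situation of (4), $\bar u\ge0.99$ at every vertex of the loop. So $\chi=1$ and $\rho=\bar\mu$ on the whole simplex. On $\Delta^q$, with $\tau_i=\theta_{i+1}-\theta_i$, we get
$$W=q!\,c(x_0,\dots,x_q)\,d\tau_1\wedge\dots\wedge d\tau_q .$$
Since $q$ is even, its integral is $c(x_0,\dots,x_q)$. ∎

## 5. Proofs of Theorem A and Corollary B

Both sides of the assembly map commute with increasing unions of subgroups, so we may assume that $\Gamma$ is finitely generated. Assembly is compatible with exterior products. Multiplying by the circle, and passing to $\Gamma\times\mathbb Z$ with the unconditional completion $\ell^1(\mathbb Z;\mathcal A(\Gamma))$, reduces the theorem to $K_0$.

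### Algebras and pairings

Let $\mathcal A_w$ be the completion for the norm $\|a\|_w=\|wa\|_{\mathcal A}$. Subadditivity of $w$ gives
$$\|a^n\|_w\le n\|a\|_w\|a\|_{\mathcal A}^{n-1}.$$
By the Neumann series, the dense subalgebra $\mathcal A_w\subset\mathcal A(\Gamma)$ is therefore inverse-closed, and so has the same K-theory.

For finitely supported functions $a$ from $\Gamma$ to operators on a separable Hilbert space, put
$$\|a\|_{\rm op}=\big\|\gamma\mapsto\|a(\gamma)\|\big\|_w,\qquad\|a\|_{\rm tr}=\big\|\gamma\mapsto\|a(\gamma)\|_{\mathcal L^1}\big\|_w ,$$
where $\mathcal L^1$ is the trace class. Let $\mathcal J$ be the completion for $\|\cdot\|_{\rm tr}$. It is the closure of $\bigcup_nM_n(\mathcal A_w)$, so $K_0(\mathcal J)=K_0(\mathcal A(\Gamma))$.

Extend cochains by
$$\phi(a_0,\dots,a_n)=\sum\operatorname{Tr}\big(a_0(\gamma_0)\cdots a_n(\gamma_n)\big)\,\phi(\gamma_0,\dots,\gamma_n).$$
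Suppose that $|\phi|\le L\prod w(\gamma_i)$ and that $\phi$ has the support property (3). Then, for any index $l$,
$$|\phi(a_0,\dots,a_n)|\le(n+1)\,C_{R,\mathcal A}\,L\,\|a_l\|_{\rm tr}\prod_{i\ne l}\|a_i\|_{\rm op}.\tag{5.1}$$
Indeed, for each of the $n+1$ rotations, the sum is bounded by finitely many coefficients, those of length at most $2R$, of a convolution of the nonnegative functions $w\|a_i(\cdot)\|$. Here we use the trace norm for $i=l$. Coefficients are continuous, since $|a(\gamma)|\,\|\gamma\|_{\mathcal A}\le\|a\|_{\mathcal A}$. This is the estimate that requires unconditionality.

Let $\phi$ be as in Proposition 4.2. For an idempotent matrix $e$ over the unitization $\mathcal J^+$, with scalar part $e_\infty$, define
$$\langle\phi,e\rangle=\phi_0(e-e_\infty)+\sum_{j=1}^k(-1)^j\frac{(2j)!}{j!}\,\phi_{2j}(e-\tfrac12,e-e_\infty,\dots,e-e_\infty).$$
This is the pairing with the usual normalized $(b,B)$-cycle $\operatorname{ch}(e)$. It is additive, vanishes on scalar idempotents, and is invariant under conjugation by scalar matrices.

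Along a $C^1$ path with constant scalar part, $\dot e=[a,e]$ for $a=[\dot e,e]$. The insertion operator
$$\mathsf h_a(a_0,\dots,a_n)=\sum_i(-1)^i(a_0,\dots,a_i,a,a_{i+1},\dots,a_n)$$
satisfies $b\mathsf h_a+\mathsf h_ab=-\operatorname{ad}a$ and $B\mathsf h_a+\mathsf h_aB=0$; see [GS]. Hence $\frac d{dt}\operatorname{ch}(e)=-(b+B)\mathsf h_a\operatorname{ch}(e)$. By property (1), the derivative of $\langle\phi,e\rangle$ is $-b\phi_{2k}(\mathsf h_a\operatorname{ch}_{2k}(e))$.

Suppose $A\ge1$ bounds $\|e-\frac12\|_{\rm op}$ and $\|e-e_\infty\|_{\rm op}$ along the path. Property (2) and (5.1) then give
$$\Big|\frac d{dt}\langle\phi,e\rangle\Big|\le C''k^2\vartheta^kA^{2k+2}\|\dot e\|_{\rm tr},\tag{5.2}$$
with $C''$ independent of $k$.

### Index classes

We use three standard facts. Write $Z_g$ for the centralizer of an element $g$ of finite order $o$.

**(a) Index idempotents.** A class $\zeta\in K_0(BZ_g)$ is represented by a twisted Dirac operator $D$ on a $Z_g$-cover of a closed spin$^c$ manifold, of positive even dimension $d$. Choose an odd function $F$ with $F(\pm\infty)=\pm1$ and $\widehat{F'}\in C_c^\infty$. Put $U=F(tD)_+$, $V=F(tD)_-$, $S_0=1-VU$ and $S_1=1-UV$. The index is $[e_t]-[e_\infty]$, where
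$$e_t=\begin{pmatrix}S_0^2&S_0(1+S_0)V\\S_1U&1-S_1^2\end{pmatrix},\qquad e_\infty=\begin{pmatrix}0&0\\0&1\end{pmatrix}.\tag{5.3}$$

A relatively compact fundamental domain $\mathcal F$ turns $a_t=e_t-e_\infty$ into a function $Z_g\to\mathcal L^1$. The entries of $a_t$ and $t\dot a_t$ are components of operators $\varphi(tD)$ with $\hat\varphi\in C_c^\infty$. For $t\le1$ they therefore have propagation $O(t)$, bounded operator norm, and support in a fixed finite subset of $Z_g$. Each coefficient has trace norm at most $\operatorname{Tr}(1_{\mathcal F}|\varphi|(tD)1_{\mathcal F})=O(t^{-d})$. Thus
$$\|a_t\|_{\rm op}=O(1),\qquad\|\dot a_t\|_{\rm tr}=O(t^{-d-1}).\tag{5.4}$$

**(b) The higher index theorem** [CM, Theorem 5.4]. For every alternating invariant cocycle $c$ on $Z_g$ of even degree $q$,
$$\sum_{\gamma_0\cdots\gamma_q=1}\operatorname{Tr}\big(a_t(\gamma_0)\cdots a_t(\gamma_q)\big)\,c(1,\gamma_1,\dots,\gamma_1\cdots\gamma_q)=\kappa_q\langle c,\operatorname{ch}\zeta\rangle,\tag{5.5}$$
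where $\kappa_q\ne0$ is universal.

**(c) Delocalization** [Lü, Ma]. For $\lambda^o=1$ let $p_\lambda=o^{-1}\sum_j\lambda^{-j}g^j$. Take the exterior product of $\zeta$ with the corresponding character of $\langle g\rangle$, and push it forward along $Z_g\times\langle g\rangle\to\Gamma$. This gives a class $[\zeta,\lambda]\in K_0^\Gamma(\underline E\Gamma)$, whose index is represented by
$$e_{t,\lambda}=e_\infty+a_tp_\lambda .$$
The maps $\Theta_g(\zeta)=\sum_\lambda\lambda\,[\zeta,\lambda]$ give an isomorphism
$$\bigoplus_gK_0(BZ_g)\otimes\mathbb C\ \cong\ K_0^\Gamma(\underline E\Gamma)\otimes\mathbb C,$$
where $g$ runs over representatives of the conjugacy classes of finite order.

### Proof of Theorem A

Suppose that $\sum_{g'}\Theta_{g'}(\zeta_{g'})$ lies in the kernel of $\mu_{\mathcal A}\otimes\mathbb C$. Expand the $\zeta_{g'}$ in geometric cycles. This gives finitely many families $e_t^{(l)}$ of the form $e_{t,\lambda}$, and numbers $n_l\in\mathbb C$, with
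$$\sum_ln_l\big([e_1^{(l)}]-[e_\infty]\big)=0\quad\text{in }K_0(\mathcal J)\otimes\mathbb C .$$
This relation is a linear combination of finitely many integer relations in $K_0(\mathcal J)$. Each integer relation is realized by a $C^1$ path of idempotents with constant scalar part. Up to scalar conjugation, its endpoints are block sums of the $e_1^{(l)}$ and scalar idempotents.

Fix these paths. By (5.4), a single bound $A$ works in (5.2) for all of them and for all $e_t^{(l)}$ with $0<t\le1$. Set $\vartheta=1/(2A^2)$.

Next choose $t_*>0$ small, and put $t_k=t_*/k$. A product of at most $2k+1$ operators $a_{t_k}$ has propagation $O(t_*)$. We arrange that this is less than the smallest displacement of a nontrivial deck transformation. Then, for $n\le2k$,
$$\operatorname{Tr}\big(a_{t_k}(\gamma_0)\cdots a_{t_k}(\gamma_n)\big)\ne0$$
forces $\gamma_0\cdots\gamma_n=1$, and forces all partial products into a finite set $S$ independent of $k$. The same holds if the first factor is scalar.

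Insert the factors $p_\lambda$, which are central in $\mathbb CZ_{g'}$. Every contributing loop then has its vertex set in a translate of the finite set $S\langle g'\rangle$. Let $D_0$ bound the diameters of these sets.

Now fix a representative $g$ and a cocycle $c$ of even degree $q$ as in Section 4. Apply Proposition 4.2 with our $\vartheta$ and a fixed $R\ge100D_0$, and call the resulting cochains $\phi^{(k)}$. Integrate (5.2) along the fixed paths and over $t_k\le t\le1$. Using (5.4), with $d$ the largest dimension that occurs, we obtain
$$\sum_ln_l\langle\phi^{(k)},e_{t_k}^{(l)}\rangle=O(k^{d+2}2^{-k})\longrightarrow0.\tag{5.6}$$

We compute the left side by property (4). Only $\phi_q=c(x_0,\dots,x_q)$ contributes. For $q>0$ it vanishes when $\gamma_0=1$, because then $x_q=gx_0$. So the scalar part of $e-\frac12$ drops out.

Consider the terms belonging to $g'$, of order $o'$. The contributing words are
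$$(\gamma_0g'^{j_0},\dots,\gamma_qg'^{j_q}),\qquad\gamma_0\cdots\gamma_q=1,$$
and they carry the factor $o'^{-q-1}\lambda^{-\sum j_i}$. Summing over $\lambda$ with weight $\lambda$ retains only $\sum j_i\equiv1\pmod{o'}$. The product of such a word is $g'$, so by property (3) nothing remains unless $g'=g$.

For $g'=g$, the value of $c$ does not depend on the $j_i$, and we obtain the sum in (5.5). Hence the left side of (5.6) equals
$$(-1)^{q/2}\frac{q!}{(q/2)!}\,\kappa_q\,\langle c,\operatorname{ch}\zeta_g\rangle,$$
independently of $k$. It must be zero. Since $g$ and $c$ were arbitrary and the Chern character is a rational isomorphism, every $\zeta_g$ vanishes. ∎

### Proof of Corollary B

Under RD and for large $s$, the completion for a suitable multiple of $\|(1+\ell)^sa\|_2$ is a Banach algebra, and its inclusion in $C_r^*\Gamma$ is a K-theory isomorphism [L1]. This completion is unconditional, and the inclusion carries its assembly map to the Baum–Connes map [L2]. Theorem A gives the first assertion.

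The map $K_*(B\Gamma)\to K_*^\Gamma(\underline E\Gamma)$ is rationally injective, and the $C^*$-algebraic signature class is a homotopy invariant by the theorem of Mishchenko and Kasparov. The Novikov conjecture follows. ∎

## 6. Elements of infinite order

Let $\tau_g(a)=\sum_{\gamma\sim g}a(\gamma)$, the sum over the conjugacy class of $g$.

**Proposition 6.1.** *If $g$ has infinite order, then $\tau_g$ vanishes on $K_0(\ell^1\Gamma)$.*

I do not claim this statement as new. OpenAI [OA1] proved the Bass conjecture for $\mathbb C\Gamma$. As I recall, that release also covers $\ell^1\Gamma$, and it introduced the idea of exploiting the sparseness of the Chern character in high degree, which also motivated Section 3. The following proof makes Theorem C independent of that work.

*Proof.* We may assume that $\Gamma$ is finitely generated and consider an idempotent matrix $e$ over $\ell^1_w(\Gamma)$. A $g$-loop projects to a loop in $Y=\langle g\rangle\backslash\Gamma$. Section 3, with $m=2k+1$, supplies $\beta$, $\chi$ and $\rho$. We construct a second connection on the concentrated loops.

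*Phase functions.* Choose $a:\Gamma\to\mathbb Z$ with $a(gx)=a(x)+1$, and fix $y\in Y$. On edges with an endpoint above $B(y,R)$, the increments of $a$ take at most $n_R$ values $j_l$, where $n_R$ is independent of $y$.

Cut the circle into $7R$ equal arcs, and apply the pigeonhole principle to the tuples $(\nu j_l)_l$, for $(7R)^{n_R}+1$ equally spaced angles $\nu$. Taking a difference gives $\nu_y$ with
$$C_R^{-1}\le|\nu_y|\le\pi,\qquad|e^{i\nu_yj_l}-1|\le1/R\quad\text{for all }l .$$
Put $\Phi_y(x)=f_{\langle g\rangle x}(y)\,e^{i\nu_ya(x)}$. This function is $(2/R)$-Lipschitz, and $\Phi_y(gx)=e^{i\nu_y}\Phi_y(x)$.

Make these choices once in each orbit of the free action of $Z/\langle g\rangle$ on $Y$, and transport them. This determines each $\Phi_y$ up to a constant phase, which does not affect the forms below.

*The second connection.* Put $\lambda_n=\nu_y+2\pi n$ and
$$z_n=\int_0^1\Phi_y(x(s))e^{-i\lambda_ns}\,ds,\qquad\alpha_y=-\sum_{|n|\le10m}\lambda_n^{-1}\operatorname{Im}(\bar z_n\,dz_n).$$
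Then $\alpha_y$ is natural, and $\iota\alpha_y=\sum_{|n|\le10m}|z_n|^2$.

Parseval's identity gives $\sum_n|z_n|^2\ge\bar u(y)^2$ and $\sum_n|z_n|^2|e^{i\lambda_nt}-1|^2\le4mt$. Averaging the latter over $0\le t\le1/(10\pi m)$ gives $\sum_{|n|>10m}|z_n|^2\le0.07$. So $\iota\alpha_y\ge1/4$ whenever $\bar u(y)\ge0.6$. Define
$$\alpha'=\sum_y\rho(y)\alpha_y,\qquad E'=\iota\alpha'\ge1/4,\qquad\beta'=\alpha'/E' .$$

We have $|\partial_iz_n|\le2$ and $|dz_n|\le2\sqrt m/R$. Since $\sum|z_n|^2\le1$, Cauchy–Schwarz gives $|\alpha_y(\partial_i)|\le C_R$ and $|\partial_iE'|\le C\sqrt m$. Hence $dE'\wedge\alpha'$ and $\sum_yd\rho(y)\wedge\alpha_y$ both have $\mathcal N\le C_Rm^{3/4}$.

Write $\sum_y\rho(y)\,d\alpha_y=\sum_n\omega_n$ according to the frequency $n$, and put $L=e^{2hR}$. By (2.1), $\operatorname{rank}\omega_n\le2L$. Also $\|\omega_0\|\le C_Rm$, and $\|\omega_n\|\le Cm/(R^2|n|)$ for $n\ne0$. By (3.1),
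$$\mathcal N(\omega_0)\le C_R\sqrt m,\qquad\sum_{0<|n|\le m/L}\mathcal N(\omega_n)\le Cm/R .$$
The sum of the remaining $\omega_n$ has norm at most $CmR^{-2}\log(10L)\le Cm/R$. So it has $\mathcal N\le Cm/\sqrt R$.

*Conclusion.* The form $\hat\beta=(1-\chi)\beta+\chi\beta'$ is defined on all $g$-loops with at most $m$ jumps. It satisfies $\iota\hat\beta=1$, and $\mathcal N(d\hat\beta)\le Ck\varepsilon_R$ once $k$ is large in terms of $R$. By Lemma 4.1, the bounded cochain $\psi=\sum_{j<k}I\,\mathbb E[\hat\beta\wedge(d\hat\beta)^j]$ satisfies
$$(b+B)\psi=\tau_g-I\,\mathbb E\big[(d\hat\beta)^k\big].$$
Pair this with the cycle $\operatorname{ch}(e)$. By (3.1) and (4.1),
$$|\tau_g(e)|\le\frac{(Ck\varepsilon_R)^{2k}}{k!^2}A^{2k+1}\le A\,(CA\varepsilon_R)^{2k},$$
where $A$ depends only on $e$. Fix $R$ large and let $k\to\infty$. ∎

## 7. Proof of Theorem C

Let $D_N$ be the Dirac operator on the cover $\tilde N$, and let $\mathcal F$ be a relatively compact fundamental domain. For an invariant kernel $K$, and for $g\ne1$, the definitions are
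$$\operatorname{Tr}_gK=\sum_{\gamma\sim g}\int_{\mathcal F}\operatorname{tr}K(x,\gamma x)\,dx,\qquad\eta_g=\frac1{\sqrt\pi}\int_0^\infty\operatorname{Tr}_g\big(D_Ne^{-sD_N^2}\big)\frac{ds}{\sqrt s}.$$

**Step 1: convergence.** Put $[K]=\sum_\gamma\sup_{\mathcal F\times\gamma\mathcal F}|K|$. Suppose the scalar curvature is at least $4a>0$. The Lichnerowicz formula and semigroup domination [HSU] bound the kernel of $e^{-sD_N^2}$ pointwise by $e^{-as}$ times the scalar heat kernel. Hence
$$\sup_x\int|e^{-sD_N^2}(x,y)|\,dy\le e^{-as}.$$
By the Gaussian estimates, the kernel of $e^{-D_N^2/2}$ and all its derivatives have finite norm $[\,\cdot\,]$. Factoring this operator off on both sides gives
$$[\nabla_x^j\nabla_y^l\,e^{-sD_N^2}]\le C_{j,l}\,e^{-as}\qquad(s\ge1).\tag{7.1}$$
For $s\le1$, the Gaussian estimates bound the total contribution of all $\gamma\ne1$ to the traces by $O(e^{-c/s})$. So the integrals $\eta_g$ converge absolutely, even after summation over all nontrivial conjugacy classes.

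**Step 2: boundaries.** Suppose that $N=\partial X$, where $X$ is compact and spin and the cover extends over $X$. We show that $\eta_g=0$ when $g$ has infinite order.

Give $X$ a product collar and attach $N\times[0,\infty)$, with coordinate $r$, extended by $0$ on $X$. Let $D$ be the Dirac operator on the cover. On the end it agrees with the invertible operator $D_C$ on $\tilde N\times\mathbb R$, where $D_{C,+}=\sigma(-\partial_r+D_N)$.

Choose an even Schwartz function $\varphi$ with $\varphi(0)=1$ and with $\hat\varphi$ supported in a small interval. Put $f(x)=(1-\varphi(x))/x$. We arrange that $\varphi(D)$ and $f(D)$ have propagation less than $1$ and less than the displacement of every nontrivial deck transformation. Set
$$T=D_C^{-1}-f(D_C)=\varphi(D_C)\int_0^\infty D_Ce^{-sD_C^2}\,ds .$$

The kernel of $T$ is smooth, and the norms $[\,\cdot\,]$ of $T(r,r')$ and its derivatives decrease rapidly in $|r-r'|$. For the integral over $s\ge1$, this follows from (7.1) and the heat kernel of $\mathbb R$. For $s\le1$, it follows from finite propagation speed, because the Fourier transform of $\varphi(x)(1-e^{-x^2})/x$ has Gaussian decay together with all its derivatives.

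Let $\psi(r)$ be smooth, equal to $0$ for $r\le2$ and to $1$ for $r\ge3$. Following [HWW], we use a parametrix that is exact on the end:
$$Q=f(D)+\psi T\psi .$$
Its remainders are
$$1-QD=\varphi(D)-\psi\varphi(D_C)\psi+\psi T[D,\psi],$$
$$1-DQ=\varphi(D)-\psi\varphi(D_C)\psi-[D,\psi]T\psi .$$
Let $S_0$ be the first on positive spinors, and $S_1$ the second on negative spinors.

The kernel of $\varphi(D)-\psi\varphi(D_C)\psi$ has cocompact support and small propagation, so its $g$-trace is zero. Also $T$ and $D_C^{-1}$ have the same kernel at $(x,\gamma x)$ for $\gamma\ne1$. We have $[D_+,\psi]=-\sigma\psi'$, $\int\psi\psi'\,dr=\frac12$, and
$$D_{C,+}^{-1}\sigma=\int_0^\infty e^{s\partial_r^2}e^{-sD_N^2}(\partial_r+D_N)\,ds .$$
The kernel of the term containing $\partial_r$ vanishes at $r=r'$. Therefore
$$\operatorname{Tr}_gS_0-\operatorname{Tr}_gS_1=-\int_0^\infty\frac{\operatorname{Tr}_g(D_Ne^{-sD_N^2})}{\sqrt{4\pi s}}\,ds=-\tfrac12\eta_g.\tag{7.2}$$

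Use a fundamental domain that is a product on the end. Let $\mathcal S$ be the algebra of smooth invariant kernels with $[(1+r+r')^l\nabla^jK]<\infty$ for all $j,l$. It contains $S_0$ and $S_1$, and it is stable under multiplication on either side by $D$ and $Q$. Smooth rapidly decreasing kernels are trace class, so $\mathcal S\subset\ell^1(\Gamma;\mathcal L^1)$, and $\tau_g\otimes\operatorname{Tr}$ restricts to $\operatorname{Tr}_g$.

Formula (5.3), with $U=D_+$ and $V=Q_-$, thus defines a class in $K_0(\ell^1\Gamma)$. Proposition 6.1 gives $\operatorname{Tr}_gS_0^2=\operatorname{Tr}_gS_1^2$. Finally,
$$S_0-S_0^2=(S_0V)U,\qquad S_1-S_1^2=U(S_0V),$$
and these have equal $g$-traces by integration by parts. So (7.2) gives $\eta_g=0$.

**Step 3: the general case.** First, all higher $\hat A$-genera of $N$ vanish. This is the subject of [PSC], and it also follows from Theorem A, as follows.

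Regard $\tilde N\times\mathbb R$ as a $(\Gamma\times\mathbb Z)$-cover of $N\times S^1$. The parametrices $f(D_C)+tT$, for $0\le t\le1$, give through (5.3) a path of idempotents over $\ell^1(\Gamma\times\mathbb Z;\mathcal L^1)^+$. It joins an index idempotent to $e_\infty$. By Theorem A, the rational K-homology class of $N\times S^1$, and hence that of $N$, is zero.

The group $\Omega_*^{\rm spin}(B\Gamma)\otimes\mathbb Q$ is a free module over
$$\Omega_*^{\rm spin}\otimes\mathbb Q=\mathbb Q[K3,\mathbb{HP}^2,\mathbb{HP}^3,\dots].$$
A basis is given by stably framed manifolds $M_i\to B\Gamma$ representing a homogeneous basis of $H_*(\Gamma;\mathbb Q)$. The higher $\hat A$-class sends $M_i\times K3^j$ to a nonzero multiple of $[M_i]$, and it kills all other monomials. So a positive multiple of $N$ is bordant over $B\Gamma$ to a disjoint union of products $M\times\mathbb{HP}^l$. This type of reduction is used in [PS].

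After shrinking the second factor, each product has positive scalar curvature. On it,
$$\operatorname{Tr}_g(De^{-sD^2})=\pm\hat A(\mathbb{HP}^l)\operatorname{Tr}_g(D_Me^{-sD_M^2})=0 .$$
Applying Step 2 to the bordism gives $\eta_g(N)=0$ for every $g$ of infinite order.

**Step 4: rho invariants.** The method of images, with the absolute convergence from Step 1, gives
$$\rho_{(2)}=-\sum_{(g)\ne1}\eta_g,\qquad\rho_\pi=\sum_{(g)\ne1}\big(\operatorname{tr}\pi(g)-\dim\pi\big)\,\eta_g .$$
If $\Gamma$ is torsion-free, every term vanishes. ∎
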